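\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\epsilon}

\title[Boundary rigidity in every signature]{Local and global boundary rigidity in every signature under convexity in two directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a manifold with boundary of dimension $n\geq3$, carrying a smooth metric of any signature. We prove that the lengths of short geodesics determine the metric, up to isometry and with H\"older stability, near every nondegenerate boundary point where the second fundamental form is positive definite on a plane. Layer stripping then gives global results. Spacelike lens data determine each member of an open set of time-dependent Lorentzian metrics, and an open set of Riemannian manifolds with arbitrary closed fibers and trapped geodesics is boundary rigid.
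\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth pseudo-Riemannian manifold of dimension $n\geq3$ whose boundary is nondegenerate. We begin with the data. A \emph{chord} is a geodesic $\gamma:[0,\ell]\to M$ that meets $\partial M$ exactly at its two end points, and does so transversally. The \emph{lens data} are the triples $(\dot\gamma(0),\ell,\dot\gamma(\ell))$. The lens rigidity problem asks whether they determine $g$ up to a diffeomorphism fixing $\partial M$. The boundary rigidity problem asks the same when only distances between boundary points are given.

For Riemannian metrics there is a large literature, see \cite{Michel,Croke91,PU,SU05,BI}. Stefanov, Uhlmann and Vasy \cite{SUV21} determined a smooth metric near a strictly convex boundary point, and globally when there is a strictly convex foliation. They had earlier proved H\"older stability within a conformal class \cite{SUV16}. Without such a foliation there are results for pairs of close metrics \cite{SU09,CGL}, for the flat product of a ball and a circle \cite{Croke14}, and for thin tubes in simple manifolds \cite{bands}.

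Much less is known for Lorentzian metrics. The problem was studied for surfaces in \cite{ADH}. For spacelike geodesics it arises in holography, where their lengths are read off from two-point functions on the boundary \cite{PR}. In higher dimensions there are results for real-analytic metrics \cite{LOY,St25} and for stationary metrics \cite{UYZ,St24}. The recent theorems for smooth time-dependent metrics in \cite{ORS1,ORS2} use solutions of the wave equation, and require one metric to be equal or close to the Minkowski metric. We know of no theorem that recovers a general smooth Lorentzian metric from its chords, even locally. One obstacle is that natural timelike boundaries are not convex. A round cylinder in anti-de Sitter space, for example, is convex in the spatial directions and concave in the time direction.

In this paper we solve the local problem in every signature, assuming convexity along one plane only, and derive global rigidity from it.\\

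Our main tool is the method of Uhlmann and Vasy \cite{UV}, in the form used for tensors in \cite{SUV18} and by Uhlmann and Zhai \cite{UZ1,UZ2}. One averages over geodesics almost tangent to the level sets of a function $x$ and conjugates by an exponential weight. One then proves ellipticity modulo the gauge, first at fiber infinity and then at finite frequencies. The arguments of \cite{UZ2} get this ellipticity from polynomial identities on a small set of directions. We use the same mechanism to discard every direction that is not close to a given plane. We work in Vasy's semiclassical version of the calculus \cite{Vasy}, and pass to the normal gauge by integrating along normals, as in \cite{SUV21}.

The nonlinear step differs from that of \cite{SUV21}, and uses no pseudolinearization. We keep the quadratic Taylor remainder and pay for lost derivatives by interpolation, a device used in \cite{SU05} for globally close metrics. Here it is applied on each superlevel set of $x$. The resulting inequality links two values of the large parameter, and an iteration of De Giorgi type \cite{DG} closes it.\\

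Near $p\in\partial M$ take boundary normal coordinates $(\rho,y)$, centered at $p$, with $\rho>0$ in the interior. Then
\begin{equation}\label{normal}
g=\pm\dd\rho^2+h_{ab}(\rho,y)\,\dd y^a\dd y^b,\qquad
\II(\omega):=-\nabla^2\rho(\omega,\omega)=\mp\tfrac12\partial_\rho h(\omega,\omega)
\end{equation}
for $\omega$ tangent to $\partial M$. A \emph{convex plane} at $p$ is a two dimensional subspace $\Pi\subset T_p\partial M$ on which $\II$ is positive definite. Given a neighborhood $U\subset\partial M$ of $p$ and an open cone $\mathc{C}\supset\Pi\setminus0$ in $\R^{n-1}$, put
\[
\mathcal P=\{(y,y')\in U\times U:\ y'-y\in\mathcal C\}.
\]
If $U$ and $\mathcal C$ are small, each pair in $\mathcal P$ is joined by a unique short geodesic $\gamma:[0,\ell]\to M$, and it is a chord. We write
\[
\sigma_g(y,y')=\ell^2g(\dot\gamma,\dot\gamma)
\]
for its signed squared length. In the Riemannian case this is the squared distance. Our local results are as follows.

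\begin{theorem}\label{thmlocal}
Let $g_1,g_2$ be smooth metrics of the same signature on $M$, and let $\Pi$ be a convex plane at $p\in\partial M$ for both. If $\sigma_{g_1}=\sigma_{g_2}$ on $\mathcal P$, for some $U$ and $\mathcal C$, then $g_1=\Psi^*g_2$ near $p$ for a local diffeomorphism $\Psi$ that fixes the boundary pointwise.
\end{theorem}

\begin{theorem}\label{thmstable}
Let $g_1$ be a smooth metric of the form \eqref{normal} on a closed half ball $H$ about $p$, let $\Pi$ be a convex plane at $p$, and let $A>0$. If $U$ and $\mathcal C$ are small enough, there are $C,\mu>0$ and a neighborhood $O$ of $p$ in $H$ such that
\[
\|g_1-g_2\|_{C^2(O)}\leq C\|\sigma_{g_1}-\sigma_{g_2}\|_{L^\infty(\mathcal P)}^{\mu}
\]
for every smooth $g_2$ of the form \eqref{normal} on $H$, with the same sign, that satisfies
\[
\|g_2\|_{C^{10n}(H)}+\|g_2^{-1}\|_{C^0(H)}\leq A,\qquad \II_{g_2}(\omega)\geq A^{-1}|\omega|^2\quad(\omega\in\Pi).
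\]
\end{theorem}

For Riemannian metrics with $\II>0$ on all of $T_p\partial M$, and with all pairs $(y,y')$ near $p$, Theorem \ref{thmlocal} is the local theorem of \cite{SUV21}. To our knowledge Theorem \ref{thmstable} is new even in that case. A convex plane exists if and only if every covector on $\partial M$ at $p$ annihilates some $\omega$ with $\II(\omega)>0$, since otherwise $\II\leq0$ on a hyperplane. The hypothesis is thus exactly what ellipticity requires.\\

For the global results let $(M_1,g_1)$ and $(M_2,g_2)$ have the same signature, the same boundary and the same induced metric on it. Vectors at the boundary are identified by matching the inward unit normals. The lens data \emph{agree on a chord} of $M_1$ if $M_2$ has a chord with the same triple. Given $x\in C^\infty(M_1)$, we say that a vector at an interior point $p$ \emph{escapes} if it is the velocity at $t=0$ of a chord $\gamma$, parametrized by an interval containing $0$, with
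\[
(x\circ\gamma)''(0)>0,\qquad x(\gamma(t))>x(p)\quad\text{for }t\neq0.
\]

\begin{theorem}\label{thmglobal}
Suppose that $\{x\geq c\}$ is compact for every $c>0$, and that each $p$ with $x(p)>0$ has a plane $\Pi_p\subset T_pM_1$ with the following properties.
\begin{itemize}
\item[(i)] If $p$ is interior, then $g_1^{-1}(\dd x,\dd x)\neq0$ at $p$, and all vectors in $\Pi_p\setminus0$ escape.
\item[(ii)] If $p\in\partial M_1$, then $\Pi_p$ is a convex plane, and $\dd x(p)$ is positive on some outward vector.
\end{itemize}
Let $\mathcal N\subset TM_1$ be an open set containing every $\Pi_p\setminus0$. If the lens data agree on all chords tangent to a vector of $\mathcal N$, there is a unique local isometry $\Psi:\{x>0\}\to M_2$ that fixes boundary points and takes interior points to interior points.
\end{theorem}

In the next two theorems $(B,g_B)$ is a compact connected Riemannian manifold of dimension at least three, which has strictly convex boundary and admits a strictly convex function.

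\begin{theorem}\label{thmlorentz}
Let $M=\R\times B$ and $g_0=-w^2(\dd\mathsf t+\vartheta)^2+g_B$, where $w>0$ is a function and $\vartheta$ is a one-form on $B$. Let $g$ be a smooth metric with $\|g-g_0\|_{C^2(M)}$ sufficiently small. Let $(M_2,g_2)$ be any connected Lorentzian manifold that has a proper function with timelike gradient, and whose lens data agree with those of $(M,g)$ on the spacelike chords. Then there is an isometry of $(M,g)$ onto $(M_2,g_2)$ fixing the boundary.
\end{theorem}

\begin{theorem}\label{thmriemann}
Let $\pi:(M,g_0)\to(B,g_B)$ be a Riemannian submersion, with $M$ compact and connected and $\partial M=\pi^{-1}(\partial B)$. If $g$ is smooth and sufficiently close to $g_0$ in $C^2$, then $(M,g)$ is determined by its lens data among all compact connected Riemannian manifolds, up to an isometry fixing the boundary. If $B$ is also simple, the boundary distance function suffices.
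\end{theorem}

In neither theorem is the second metric assumed close to the first. Theorem \ref{thmlorentz} covers round cylinders of any radius in Minkowski and anti-de Sitter space of dimension at least four, and their small time-dependent perturbations. Theorem \ref{thmriemann} covers every warped product $g_B+w^2g_F$ with $F$ closed and connected. If $w$ has a strict interior maximum, an open set of geodesics is trapped.

Two limitations should be kept in mind. A Lorentzian light cone contains no plane, so we obtain nothing from causal geodesics alone. Nor do we settle Michel's conjecture that all simple manifolds are boundary rigid; these need not have convex foliations \cite{Amar,Lam}.

Section \ref{seclinear} contains a weighted estimate for the linearized problem. Theorems \ref{thmlocal} and \ref{thmstable} are proved in Section \ref{seclocal}, and Theorems \ref{thmglobal}--\ref{thmriemann} in Section \ref{secglobal}.

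\section{Ray transform of $2$ tensors near a convex plane}\label{seclinear}

Let $g$ be a smooth metric of the form \eqref{normal}, extended in that form to $\rho<0$, and let $\Pi$ be a convex plane at $p$. Put
\[
x=-\rho-\kappa|y|^2,
\]
with $\kappa>0$ so small that $\nabla^2x$ is positive definite on $\Pi$. We use the coordinates $z=(x,y)$, so that $M$ is locally the set $\{x\leq-\kappa|y|^2\}$. The index $0$ refers to $x$, the indices $a,b$ refer to $y$, and $i,j,k$ run over both. The lines $t\mapsto(t,y)$ are geodesics, so
\begin{equation}\label{christoffel}
\Gamma^k_{00}=0.
\end{equation}
The quadratic form $\alpha(z,\omega)=-\frac12\Gamma^0_{ab}(z)\omega^a\omega^b$ is positive definite on $\Pi$ at $z=0$. Fix a bounded open neighborhood $\mathcal D\subset\R^{n-1}$ of the unit circle of $\Pi$, with $\overline{\mathcal D}\subset\mathcal C$, on which $\alpha(0,\omega)\geq3\alpha_0>0$.

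Only the connection matters in this section. We replace $\Gamma(z)$ by $\Gamma(0)+\chi_0(z)(\Gamma(z)-\Gamma(0))$, where $0\leq\chi_0\leq1$ is a cutoff equal to $1$ near $0$. This gives a torsion-free connection on $\R^n$ that satisfies \eqref{christoffel} and is unchanged near $p$. We take the support of $\chi_0$ so small that $\alpha\geq2\alpha_0$ on $\R^n\times\mathcal D$. It will be reduced once more in Section \ref{secelliptic}.

Let $\gamma_{z,v}$ be the geodesic from $z$ with velocity $v=(\lambda,\omega)$. If $t_0>0$ is small, then
\begin{equation}\label{convex}
x(\gamma_{z,v}(t))\geq x+\lambda t+\alpha_0t^2\qquad\text{for }|t|\leq2t_0,\ |\lambda|\leq t_0,\ \omega\in\mathcal D.
\end{equation}
Take $\chi\in C_c^\infty((-2t_0,2t_0))$ equal to $1$ on $[-t_0,t_0]$. For a symmetric $2$-tensor $f$ define
\[
If(z,v)=\int\chi(t)f\big(\dot\gamma_{z,v}(t),\dot\gamma_{z,v}(t)\big)\,\dd t,
\]
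and let $\mathcal V_\tau=(-\tau^{-1/2},\tau^{-1/2})\times\mathcal D$.

\begin{proposition}\label{linear}
For all large $\tau$ and all $f=f_{ab}\,\dd y^a\dd y^b$ with coefficients in $C_c^\infty(\R^n)$,
\[
\|e^{\tau x}f\|_{L^2}\leq C\tau^{1/2}\sup_{v\in\mathcal V_\tau}\sum_{|\beta|\leq3}\|e^{\tau x}\partial_z^\beta If(\cdot,v)\|_{L^2}.
\]
\end{proposition}

\subsection{The modified normal operator}
Put $\eps=\tau^{-1/2}$ and rescale:
\[
\hat z=(\hat x,\hat y)=(x/\eps^2,y/\eps),\qquad T=t/\eps,\qquad V=(\Lambda,\omega)=(\lambda/\eps,\omega).
\]
In the new coordinates the Christoffel symbols are $\hat\Gamma^0_{ab}=\Gamma^0_{ab}(z)$, and every other one is $\Gamma^k_{ij}(z)$ times a positive power of $\eps$.

Let $S^m$ consist of the matrix functions $a(\eps,z,\zeta)$ such that $|\partial_z^\beta\partial_\zeta^{\beta'}a|\leq C\langle\zeta\rangle^{m-|\beta'|}$, uniformly in $\eps$ and $z$. Let $\Psi^m$ consist of the operators $a(\eps,\eps^2\hat x,\eps\hat y,D_{\hat z})$. This is the algebra of \cite[Section 2]{Vasy}, and we use only its standard properties. Its elements are uniformly bounded from $H^s(\R^n_{\hat z})$ to $H^{s-m}(\R^n_{\hat z})$. The symbol of a product is the product of the symbols modulo $\eps S^{m+m'-1}$, and similarly for adjoints. If $|aF|\geq c\langle\zeta\rangle^m|F|$, there is a left inverse in $\Psi^{-m}$ modulo $\bigcap_k\eps^k\Psi^{-k}$. Equality modulo this residual class is written $\equiv$.

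The rescaled geodesic from $\hat z$ with velocity $V$ is denoted by $T\mapsto\hat z+(X,Y)$, and its velocity by $P$. For $\psi\in C_c^\infty(\mathcal V_1;\R^L)$ and a symmetric matrix function $F(\hat z)$ define
\[
NF(\hat z)=\iint\psi(V)\chi(\eps T)e^{-X}F_{ij}\big(\hat z+(X,Y)\big)P^iP^j\,\dd T\,\dd V.
\]
The symmetric differential, conjugated by $e^{\hat x}$, is
\[
(Du)_{ij}=\tfrac12(\partial_i'u_j+\partial_j'u_i)-\hat\Gamma^k_{ij}u_k,\qquad
\partial_0'=\partial_{\hat x}-1,\quad\partial_a'=\partial_{\hat y^a}.
\]
Along a rescaled geodesic we have
\begin{equation}\label{total}
e^{-X}(Du)_{ij}P^iP^j=\frac{\dd}{\dd T}\big(e^{-X}u_iP^i\big).
\end{equation}

\begin{lemma}\label{symbol}
We have $N\in\Psi^{-1}$ and $ND\equiv0$. If $a$ is the symbol of $N$, then $\langle\zeta\rangle a$ is smooth up to $\eps=0$ and up to the sphere at infinity in $\zeta$, uniformly in $z$. For $|\theta|=1$,
\begin{equation}\label{fiber}
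\lim_{r\to\infty}r\,a(\eps,z,r\theta)F=2\pi\int_{\theta^\perp}\psi(V)F(V,V)\,\dd V.
\end{equation}
With $\zeta=(\xi,\eta)$, $\alpha=\alpha(z,\omega)$ and $P=(\Lambda+2\alpha T,\omega)$,
\begin{equation}\label{finite}
a(0,z,\zeta)F=\iint\psi(V)e^{(\mathrm i\xi-1)(\Lambda T+\alpha T^2)+\mathrm iT\eta\cdot\omega}F(P,P)\,\dd T\,\dd V.
\end{equation}
\end{lemma}

\begin{proof}
By Taylor's formula,
\[
\gamma_{z,v}(t)=z+tw,\qquad w=v+tb_1(z,v,t),\qquad\dot\gamma_{z,v}(t)=v+tb_2(z,v,t).
\]
For $t_0$ small the map $v\mapsto w$ is invertible on the bounded set in question, with inverse $v=w+tb_3(z,w,t)$. All derivatives of $b_1,b_2,b_3$ are bounded. For a vector $b=(b^0,b')$ write $b^\eps=(b^0,\eps b')$, and set $w=(\eps W^0,W')$. Then
\[
(X,Y)=TW,\qquad W=V+Tb_1^\eps,\qquad P=V+Tb_2^\eps,\qquad V=W+Tb_3^\eps.
\]
Changing variables from $V$ to $W$ gives
\[
NF(\hat z)=\iint\mathsf A(T,W)F(\hat z+TW)\,\dd T\dd W,\qquad a=\iint e^{\mathrm iT\zeta\cdot W}\mathsf A\,\dd T\dd W,
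\]
where
\[
\mathsf AF=\psi(V)\chi(\eps T)e^{-TW^0}F(P,P)\,|\det\partial_wv|.
\]
On the support of $\mathsf A$ we have $|W|\leq C\langle T\rangle$, and $TW^0\geq\alpha_0T^2-|T|$ by \eqref{convex}. Each derivative in $(\eps,z,T,W)$ costs at most a power of $\langle T\rangle$. Hence $\mathsf A$ is a Schwartz function of $(T,W)$, smooth in $(\eps,z)$ up to $\eps=0$, with uniform bounds.

Put $\widehat{\mathsf A}(s,W)=\int e^{\mathrm iTs}\mathsf A(T,W)\,\dd T$. Then
\[
a(r\theta)=\int\widehat{\mathsf A}(r\theta\cdot W,W)\,\dd W=\frac1r\int_\R\int_{\theta^\perp}\widehat{\mathsf A}\Big(s,W+\frac sr\theta\Big)\dd W\dd s.
\]
The double integral is smooth in $(1/r,\theta)$ up to $1/r=0$. There it equals $2\pi\int_{\theta^\perp}\mathsf A(0,W)\,\dd W$. This proves the symbol estimates and \eqref{fiber}. At $\eps=0$ we have $X=\Lambda T+\alpha T^2$ and $Y=T\omega$, which gives \eqref{finite}.

By \eqref{total}, $ND$ is an operator of the same form, with amplitude
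\[
-\eps\chi'(\eps T)\psi(V)e^{-TW^0}P\,|\det\partial_wv|.
\]
It is supported in $|T|\geq t_0/\eps$, so all its Schwartz seminorms are $O(\eps^\infty)$. Integration by parts in $W$ gives rapid decay in $\zeta$. Thus $ND\equiv0$.
\end{proof}

\subsection{Ellipticity}\label{secelliptic}
Here we set $\eps=0$ and $z=0$. Let $d(\zeta)$ be the symbol of $D$. At a point $\theta$ of the sphere at infinity, $\langle\zeta\rangle^{-1}d(\zeta)$ becomes the injective map $u\mapsto\mathrm i\theta\otimes^su$. At a finite point,
\begin{equation}\label{triangular}
(d(\zeta)u)_{00}=(\mathrm i\xi-1)u_0,\qquad2(d(\zeta)u)_{0a}=(\mathrm i\xi-1)u_a+\mathrm i\eta_au_0.
\end{equation}
So $d(\zeta)$ is injective there too, and $|d(\zeta)u|\geq c\langle\zeta\rangle|u|$.

\begin{lemma}\label{ellfiber}
If \eqref{fiber} vanishes for every $\psi$, then $F=\theta\otimes^su$ for some $u$.
\end{lemma}

\begin{proof}
Write $\theta=(\xi,\eta)$. Since $\Pi$ is a plane, it contains a unit vector $\omega$ with $\eta\cdot\omega=0$. Then $(0,\omega)\in\theta^\perp\cap\mathcal V_1$. The quadratic form $F$ therefore vanishes on a nonempty open subset of $\theta^\perp$, and hence on all of $\theta^\perp$. So it is divisible by $\theta$.
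\end{proof}

\begin{lemma}\label{ellfinite}
If \eqref{finite} vanishes for every $\psi$, then $F=d(\zeta)u$ for some $u$.
\end{lemma}

\begin{proof}
By \eqref{total}, the $T$-integral in \eqref{finite} vanishes on the range of $d(\zeta)$. By \eqref{triangular} we can subtract an element of this range from $F$ so that $F_{0j}=0$ for all $j$. The $T$-integral is then
\[
F_{ab}\omega^a\omega^b\Big(\frac{\pi}{s\alpha}\Big)^{1/2}\exp\frac{(\mathrm i\eta\cdot\omega-s\Lambda)^2}{4s\alpha},\qquad s=1-\mathrm i\xi.
\]
It vanishes on $\mathcal V_1$. Hence $F_{ab}\omega^a\omega^b=0$ on the open set $\mathcal D$, and $F=0$.
\end{proof}

An element of the range of $d$ that is annihilated by $d^*$ is zero. So, at each point of the radial compactification of $\R^n_\zeta$, the two lemmas provide finitely many scalar functions $\psi$ for which the map
\[
F\mapsto\big(\langle\zeta\rangle aF,\ \langle\zeta\rangle^{-1}d^*F\big)
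\]
is injective. The same functions work at nearby points. By compactness a single vector-valued $\psi$ works everywhere, and we fix it.

At $\eps=0$ both symbols depend on $z$ only through $\Gamma^0_{ab}(z)$, and they do so continuously. If the support of $\chi_0$ is small, and then $\eps$ is small, we obtain for all $z$ and $\zeta$
\begin{equation}\label{elliptic}
\langle\zeta\rangle|aF|+\langle\zeta\rangle^{-1}|d^*F|\geq c|F|,\qquad|du|\geq c\langle\zeta\rangle|u|.
\end{equation}

\subsection{The gauge condition and the proof of Proposition \ref{linear}}
By \eqref{elliptic} there are $E\in\Psi^1$ and $E'\in\Psi^{-1}$ with
\[
EN+E'D^*\equiv\mathrm{Id}.
\]
Let $Q\in\Psi^{-1}$ be a parametrix of $D^*D$ composed with $D^*$. Then $D^*(\mathrm{Id}-DQ)\equiv0$, and $NDQ\equiv0$ by Lemma \ref{symbol}. Multiplying the last display on the right by $\mathrm{Id}-DQ$ gives $\mathrm{Id}-DQ\equiv EN$. Thus every $F\in C_c^\infty$ splits as
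\begin{equation}\label{split}
F=Du+G,\qquad u=QF,\qquad\|G\|_{H^2}\leq C\|NF\|_{H^3}+C\eps\|F\|_{L^2},
\end{equation}
with norms taken in $\hat z$.

Suppose now that $F_{0j}=0$ for all $j$. By \eqref{christoffel}, the corresponding components of \eqref{split} read
\[
(\partial_{\hat x}-1)u_0=-G_{00},\qquad(\partial_{\hat x}-1)u_a=-\partial_{\hat y^a}u_0-2G_{0a}+2\hat\Gamma^k_{0a}u_k.
\]
The operator $(\partial_{\hat x}-1)^{-1}$ has norm at most one on every $H^s(\R^n)$, and $\hat\Gamma^k_{0a}=O(\eps)$ with all derivatives. Therefore
\[
\|u_0\|_{H^2}\leq\|G\|_{H^2},\qquad\|u\|_{H^1}\leq C\|G\|_{H^2}+C\eps\|u\|_{H^1}.
\]
For small $\eps$ it follows that $\|F\|_{L^2}\leq C\|G\|_{H^2}$, and then by \eqref{split} that
\[
\|F\|_{L^2}\leq C\|NF\|_{H^3}.
\]
Finally take $F_{ab}(\hat z)=e^{\tau x}f_{ab}(z)$ and $F_{0j}=0$. Then
\[
NF=\tau^{1/2}e^{\tau x}\int\psi(V)\,If\big(z,(\eps\Lambda,\omega)\big)\,\dd V.
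\]
We have $\tau x=\hat x$, $\partial_{\hat x}=\eps^2\partial_x$ and $\partial_{\hat y}=\eps\partial_y$, and the Jacobian of $z\mapsto\hat z$ appears on both sides. This proves Proposition \ref{linear}.\qed

\section{Local rigidity and stability}\label{seclocal}

We assume the hypotheses of Theorem \ref{thmstable} and put $K=10n$. Let $\delta>0$ be any upper bound for $|\sigma_{g_1}-\sigma_{g_2}|$ on $\mathcal P$. We may assume that $\delta$ is small. Constants and neighborhoods are independent of $g_2$ and $\delta$, and we shrink $H$ and $U$ finitely many times without renaming them.

On a cube $Q_R$ of side $R\leq1$ we have, for $j\leq K$ and $q\in\{2,\infty\}$,
\begin{equation}\label{cube}
\|\partial^ju\|_{L^\infty(Q_R)}\leq C\big(R^{-j-n/q}\|u\|_{L^q(Q_R)}+R^{K-j}\|u\|_{C^K(Q_R)}\big).
\end{equation}
This follows by comparing $u$ with its Taylor polynomial. Let $u$ range over a bounded subset of $C^K(\R^n)$, with supports in a fixed compact set. Optimizing in $R$ gives, on every half space $S=\{x\geq-r\}$,
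\begin{equation}\label{interp}
\|u\|_{C^1(S)}\leq C\|u\|_{L^2(S)}^{9/10},\qquad\|u\|_{C^3(S)}\leq C\|u\|_{L^\infty(S)}^{9/10}.
\end{equation}
Indeed, the exponents obtained are $(K-1)/(K+n/2)$ and $1-3/K$, and both are at least $9/10$. It is essential that the same half space appears on both sides.

\subsection{Linearization}

\begin{lemma}\label{quadratic}
There are $\nu>0$ and a smooth tensor $f=f_{ab}\,\dd y^a\dd y^b$ on a ball about $p$, vanishing for $\rho\leq0$, such that
\[
\|f\|_{C^K}\leq C,\qquad\|g_2-g_1-f\|_{C^2(H)}\leq C\delta^\nu.
\]
Moreover, if $(y,y')\in\mathcal P$, $\ell=|y'-y|$ and $\gamma:[0,\ell]\to M$ is the short $g_1$-chord from $y$ to $y'$, then
\begin{equation}\label{quad}
\Big|\int_0^\ell f(\dot\gamma,\dot\gamma)\,\dd t\Big|\leq C\delta^\nu+C\sup_\gamma\big(|f|+|\partial f|\big)^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $e=g_2-g_1$, which has only $\dd y^a\dd y^b$ components. Write $y'=y+\ell\omega$, where $\omega\in\mathcal C$ and $|\omega|=1$. Note that a quadratic form is controlled by its values on such $\omega$.

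\textit{Step 1: an exact formula.} We have $\sigma_{g_j}=\ell^2h_j(0,y)(\omega,\omega)+O(\ell^3)$. Taking $\ell=\delta^{1/3}$ shows that $|e(0,y)|\leq C\delta^{1/3}$. So the metrics $g^s=g_1+se$, $0\leq s\leq1$, are uniformly nondegenerate near $p$. By \eqref{normal} their second fundamental forms are $\II^s=(1-s)\II_{g_1}+s\II_{g_2}$, and $\II^s_y(\omega)\geq c>0$.

Let $\gamma_s:[0,\ell]\to M$ be the short $g^s$-geodesic from $y$ to $y'$. The geodesic equation gives
\begin{equation}\label{chord}
\dot\gamma_s=(0,\omega)+O(\ell),\qquad\rho(\gamma_s(t))=\tfrac12t(\ell-t)\big(\II_y^s(\omega)+O(\ell)\big).
\end{equation}
Now $\sigma_{g^s}=\ell\int_0^\ell g^s(\dot\gamma_s,\dot\gamma_s)\,\dd t$, and geodesics are critical points of this integral. Differentiating in $s$ and integrating again yields
\begin{equation}\label{variation}
\sigma_{g_2}-\sigma_{g_1}=\ell\int_0^1\!\!\int_0^\ell e(\dot\gamma_s,\dot\gamma_s)\,\dd t\,\dd s.
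\end{equation}

\textit{Step 2: the jet at the boundary.} For Riemannian metrics this step goes back to \cite{LSU,SU05}. For $1\leq k<K$ write
\[
e=\sum_{j\leq k}\rho^je_j(y)+O(\rho^{k+1}).
\]
By \eqref{chord}, the term $\rho^ke_k$ and the remainder contribute
\[
\ell^{2k+2}\big(c_k(y,\omega)\,e_k(y)(\omega,\omega)+O(\ell)\big),\qquad c_k\geq c>0,
\]
to \eqref{variation}. On a slightly smaller neighborhood this gives
\[
|e_k|\leq C\ell+C\ell^{-2k-2}\Big(\delta+\sum_{j<k}\sup|e_j|\Big).
\]
Choosing $\ell$ to be a small power of $\delta$ and arguing by induction, we find $\nu\in(0,\frac12)$ such that $|e_k|\leq C\delta^{K\nu}$ for all $k<K$.

Put $R=\delta^\nu$. In the layer $0\leq\rho\leq2R$ we have $|e|\leq CR^K$, and so $|\partial^je|\leq CR^{K-j}$ for $j\leq K$ by \eqref{cube}. Take a smooth $\chi_1$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $f=\chi_1(\rho/R)e$ satisfies the first two bounds of the lemma.

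\textit{Step 3: the remainder.} Let $m_\gamma=\sup_\gamma(|e|+|\partial e|)$, where $\gamma=\gamma_0$. Along $\gamma$, the Christoffel symbols of $g^s$ and $g_1$ differ by $O(m_\gamma)$. Hence $\Delta=\gamma_s-\gamma$ satisfies
\[
|\ddot\Delta|\leq C(|\Delta|+|\dot\Delta|+m_\gamma),\qquad\Delta(0)=\Delta(\ell)=0.
\]
Since $\ell$ is small, $|\Delta|+|\dot\Delta|\leq Cm_\gamma$. Expanding $e$ about $\gamma(t)$, and using that its second derivatives are bounded, we get
\[
|e(\dot\gamma_s,\dot\gamma_s)-e(\dot\gamma,\dot\gamma)|\leq Cm_\gamma^2.
\]
By \eqref{variation}, $|\int_0^\ell e(\dot\gamma,\dot\gamma)\,\dd t|\leq\delta/\ell+Cm_\gamma^2$. The integral is also $O(\ell)$, so in all cases it is $O(\delta^{1/2}+m_\gamma^2)$. Replacing $e$ by $f$ gives \eqref{quad}.
\end{proof}

\subsection{The iteration and the proof of the local results}

\begin{proof}[Proof of Theorem \ref{thmstable}]
We apply Section \ref{seclinear} with $g=g_1$. Fix a small $c_0>0$, and multiply the tensor of Lemma \ref{quadratic} by a function of $x$ equal to $1$ for $x\geq-2c_0$ and to $0$ for $x\leq-3c_0$. The product, still called $f$, is supported in the small compact set
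\[
\{-3c_0\leq x\leq-\kappa|y|^2\}.
\]
Both $f$ and $If(\cdot,v)$ are bounded in $C^K(\R^n)$, with supports in a fixed compact set. Define
\[
m(r)=\|f\|_{L^2(\{x\geq-r\})},\qquad\Theta(\tau)=\sup_{r\geq0}e^{-\tau r}m(r).
\]
Clearly $\Theta(\tau)\leq\|e^{\tau x}f\|_{L^2}$. Since $f$ vanishes for $x\geq0$, we have $m(r)\leq Cr^K$, and so
\begin{equation}\label{start}
\Theta(\tau)\leq C\tau^{-K}.
\end{equation}

\textit{Step 1: the transform on a half space.} Let $\tau$ be large, $v\in\mathcal V_\tau$, $0\leq r\leq c_0$ and $x(z)\geq-r$. By \eqref{convex}, $x\geq x(z)-C_1/\tau$ along $\gamma_{z,v}$, where $C_1=1/(4\alpha_0)$. So the geodesic stays where the cutoff in $x$ equals $1$. Also $If(z,v)=0$ if $x(z)>C_1/\tau$.

Suppose that $\gamma_{z,v}$ meets the support of $f$. By \eqref{convex}, $x>0$ on it outside an interval $|t|\leq C\sqrt{c_0}$. If $c_0$ is small, then on this interval $\chi=1$, the connection is that of $g_1$, the velocity is close to $(0,\omega)$, and $\rho\circ\gamma_{z,v}$ is strictly concave. Thus $If(z,v)$ is, up to a bounded factor, the integral of $f$ over one short chord with end points in $\mathcal P$. From \eqref{quad} and the first inequality in \eqref{interp},
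\[
\|If(\cdot,v)\|_{L^\infty(\{x\geq-r\})}\leq C\delta^\nu+C\,m(r+C_1/\tau)^{9/5}.
\]
Put $\delta_*=\delta^{\nu/2}$. As $\frac95\cdot\frac9{10}>\frac32$, the second inequality in \eqref{interp} gives
\[
\|If(\cdot,v)\|_{C^3(\{x\geq-r\})}\leq C\delta_*+C\,m(r+C_1/\tau)^{3/2}.
\]

\textit{Step 2: a recursion for $\Theta$.} Note that $e^{-\tau r}m(r)^{3/2}\leq\Theta(2\tau/3)^{3/2}$ for every $r\geq0$. If $-c_0\leq x(z)\leq C_1/\tau$, we apply Step 1 with $r=\max(0,-x(z))$ and obtain
\[
e^{\tau x}|\partial_z^\beta If(z,v)|\leq C\delta_*+C\,\Theta(2\tau/3)^{3/2},\qquad|\beta|\leq3.
\]
If $x(z)<-c_0$, the left side is at most $Ce^{-c_0\tau}$. Proposition \ref{linear} now shows that, for some $C_0\geq1$ and all large $\tau$,
\begin{equation}\label{recursion}
\Theta(\tau)\leq C_0\tau^{1/2}\big(\Theta(2\tau/3)^{3/2}+e^{-c_0\tau}+\delta_*\big).
\end{equation}

\textit{Step 3: iteration.} Let $a_0=(4C_0)^{-2}$. Choose $\tau_0\geq\max(1,2/c_0)$ so large that, for $\tau\geq\tau_0$, \eqref{recursion} holds and
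\[
\Theta(\tau)\leq\frac{a_0}{3\tau},\qquad2C_0\tau^{1/2}e^{-c_0\tau/2}\leq\frac{a_0}{2\tau}.
\]
This is possible by \eqref{start}, with $\tau_0$ independent of $g_2$ and $\delta$. Put $b=1/\tau_0$ and $\tau_k=(3/2)^k\tau_0$. We claim that
\begin{equation}\label{induction}
\Theta(\tau_k)\leq\frac{a_0}{\tau_k}e^{-b\tau_k}\qquad\text{as long as }\delta_*\leq e^{-c_0\tau_k}.
\end{equation}
For $k=0$ this holds by the choice of $\tau_0$. If it holds for $k-1$, the first term on the right of \eqref{recursion} at $\tau=\tau_k$ is at most
\[
C_0\Big(\frac32\Big)^{3/2}\frac{a_0^{3/2}}{\tau_k}e^{-b\tau_k}\leq\frac{a_0}{2\tau_k}e^{-b\tau_k}.
\]
The sum of the other two terms obeys the same bound, because $b\leq c_0/2$. This proves \eqref{induction}.

For small $\delta$, take the largest $k$ with $\delta_*\leq e^{-c_0\tau_k}$. Then $\tau_k\geq\frac2{3c_0}\log(1/\delta_*)$, and
\[
m(b/2)\leq e^{b\tau_k/2}\Theta(\tau_k)\leq e^{-b\tau_k/2}\leq\delta_*^{\,b/(3c_0)}.
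\]
By \eqref{interp} and Lemma \ref{quadratic}, $\|g_1-g_2\|_{C^2(O)}\leq C\delta^\mu$ on $O=H\cap\{x>-b/2\}$. It remains to let $\delta$ decrease to $\|\sigma_{g_1}-\sigma_{g_2}\|_{L^\infty(\mathcal P)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlocal}]
Write each metric in its own boundary normal coordinates, using the same $y$ on $\partial M$. The induced boundary metrics agree by Step 1 of Lemma \ref{quadratic}. The signatures are equal, so the signs in \eqref{normal} agree as well. The bounds of Theorem \ref{thmstable} hold for some $A$, and hence the two coordinate expressions coincide near $p$. The transition map between the two coordinate systems is the required $\Psi$.
\end{proof}

\section{Global rigidity}\label{secglobal}

\subsection{Layer stripping}
Call a local isometry from an open subset of $M_1$ to $M_2$ \emph{admissible} if it fixes boundary points and takes interior points to interior points. Its differential at a boundary point is the identification used to compare lens data. Every local isometry satisfies
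\begin{equation}\label{affine}
\partial_i\partial_j\Psi^k=(\Gamma_1)^l_{ij}\,\partial_l\Psi^k-(\Gamma_2)^k_{lm}(\Psi)\,\partial_i\Psi^l\partial_j\Psi^m.
\end{equation}
On a connected set it is therefore determined by its $1$-jet at one point.

\begin{lemma}\label{extend}
Let $\Psi$ be admissible on $\Omega$. Let $\gamma$ be a chord on which the lens data agree, and which lies in $\Omega$ except at one parameter value, where it passes through an interior point $p$. Suppose that near $p$ the set $\Omega$ is one side of a hypersurface, or the complement of a submanifold of codimension at least two. Then $\Psi$ extends smoothly to a neighborhood of $p$, the point $\Psi(p)$ is interior, and $\dd\Psi(p)$ is a linear isometry.
\end{lemma}

\begin{proof}
Let $p=\gamma(t_1)$, and let $\tilde\gamma$ be the chord of $M_2$ with the same data. For $t<t_1$ we have $\Psi\circ\gamma=\tilde\gamma$, and $\dd\Psi$ intertwines the parallel transports. As $t$ increases to $t_1$, the $1$-jet of $\Psi$ at $\gamma(t)$ therefore converges to a pair $(q,L)$. Here $q=\tilde\gamma(t_1)$ is interior and $L$ is a linear isometry.

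By \eqref{affine}, the derivative of the $1$-jet is bounded as long as the jet stays in a fixed compact neighborhood of $(q,L)$. Any two points of $\Omega$ near $p$ are joined within $\Omega$ by a path whose length is comparable to their distance. So the jet stays in that neighborhood at all points of $\Omega$ close enough to $p$. Differentiating \eqref{affine} bounds all derivatives of $\Psi$ there. They are thus Lipschitz, and $\Psi$ extends smoothly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmglobal}]
For $c\geq0$, the function $x$ attains a maximum on each component of $\{x>c\}$. By (i) it does so at a boundary point. Hence $\{x>c\}$ carries at most one admissible map.

Let $c$ be the infimum of the positive levels for which such a map exists; it exists trivially for large levels. By uniqueness there is an admissible $\Psi$ on $\{x>c\}$. Suppose that $c>0$. We show that each $p$ with $x(p)=c$ has a neighborhood carrying an admissible map $\Psi_p$ that agrees with $\Psi$ where $x>c$.

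\textit{Case 1: $p\in\partial M_1$.} The lens data agree on the short chords with directions near $\Pi_p$. By \eqref{chord}, the normal component of their initial velocity is $\frac12\ell\,\II(\omega)+O(\ell^2)$, for either metric. So $\Pi_p$ is a convex plane for $g_2$ too, and $\sigma_{g_1}=\sigma_{g_2}$ on a set $\mathcal P$. Theorem \ref{thmlocal} gives $\Psi_p$. By (ii), every nearby point with $x>c$ is joined to the boundary by a short curve along which $x$ increases. The maps $\Psi$ and $\Psi_p$ have the same $1$-jet at its boundary end, and so they agree along it.

\textit{Case 2: $p$ is interior.} Apply Lemma \ref{extend} to a chord tangent to $\Pi_p$. It gives a local diffeomorphism $\tilde\Psi$ near $p$ that extends $\Psi$. The metric $\tilde g=\tilde\Psi^*g_2$ equals $g_1$ where $x\geq c$. For both metrics the region $\{x\leq c\}$ has nondegenerate boundary near $p$, and $\Pi_p$ is a convex plane.

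Take a short $g_1$-chord of this region, with direction near $\Pi_p$, and continue it both ways. The unit circle of $\Pi_p$ is compact and consists of escaping vectors. By strict convexity of $x$ along the geodesic near $p$, and by continuity farther away, both continuations stay in $\{x>c\}$ and reach $\partial M_1$ transversally. We thus obtain a chord $\gamma$ of $M_1$ on which the lens data agree.

The corresponding chord of $M_2$ equals $\Psi\circ\gamma$ on the first piece, because the initial vectors agree. It equals $\Psi\circ\gamma$ on the last piece, because the final vectors and the parameter lengths agree. Its middle piece is short, and pulls back to a $\tilde g$-geodesic with the same end points, initial velocity and parameter length as the given short chord. Therefore $\sigma_{\tilde g}=\sigma_{g_1}$ on a set $\mathcal P$ in $\{x=c\}$.

By Theorem \ref{thmlocal}, the two metrics have the same expression for $x\leq c$ in their normal coordinates from $\{x=c\}$. For $x\geq c$ this is already true. Composing $\tilde\Psi$ with the transition between these coordinates gives $\Psi_p$.

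In both cases the germ $\Psi_p$ is unique. So these germs, together with those of $\Psi$, vary continuously over the compact set $\{x\geq c\}$. They define an admissible map on a neighborhood of that set, which contains $\{x>c'\}$ for some $c'<c$. This contradiction shows that $c=0$.
\end{proof}

\subsection{Proof of Theorems \ref{thmlorentz} and \ref{thmriemann}}
Let $\varphi$ be a strictly convex function on $B$, and let $\rho_B$ be the distance to $\partial B$. For small $\rho_0$, the function equal to $e^{-1/(\rho_0-\rho_B)}$ where $\rho_B<\rho_0$, and to $0$ elsewhere, is convex. After adding a large multiple of it, we may assume that the outward derivative of $\varphi$ is positive. Every critical point of $\varphi$ is a nondegenerate minimum, so the gradient flow shows that there is exactly one, say $b_0$. It is interior. We normalize $\varphi(b_0)=0$, and then $0\leq\varphi\leq C|\dd\varphi|^2$.

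In both theorems the projection $\pi:(M,g_0)\to(B,g_B)$ is a pseudo-Riemannian submersion. We regard $\varphi$ as a function on $M$, and put $Z=\pi^{-1}(b_0)$. This is a submanifold of codimension at least three. Let $\mathcal H$ be the set of $g_0$-horizontal unit vectors. It is compact, in the Lorentzian case modulo translations in $\mathsf t$. A $g_0$-geodesic that starts in $\mathcal H$ stays horizontal and projects to a geodesic of $B$ \cite[Chapter 7]{ONeill}. Along it $\varphi$ is uniformly convex, and it leaves $M$ within bounded time.

By continuous dependence, if $g$ is close to $g_0$, there is a neighborhood $\mathcal N_0$ of $\mathcal H$ with the following properties. A $g$-geodesic that starts in $\mathcal N_0$ is spacelike, keeps its velocity close to $\mathcal H$, and leaves $M$ within bounded time in both directions. Along it
\begin{equation}\label{horizontal}
(\varphi\circ\gamma)''\geq c>0.
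\end{equation}
Moreover $\II_g>0$ on boundary directions close to $\mathcal H$. So if such a geodesic passes through an interior point, it cannot reach the boundary tangentially, and it is a chord.

\begin{lemma}\label{whole}
If the lens data of $(M,g)$ and $(M_2,g_2)$ agree on all chords tangent to a vector of $\mathcal N_0$, there is an admissible map $\Psi:M\to M_2$.
\end{lemma}

\begin{proof}
In the Riemannian case take $x=\varphi$. In the Lorentzian case take $x=\varphi-\beta\mathsf t^2$, with $\beta>0$ small. On $\{x>0\}$ we then have
\[
\beta|\mathsf t|\leq(\beta\varphi)^{1/2}\leq C\beta^{1/2}|\dd\varphi|.
\]
So $\dd x$ is spacelike there, and it is positive on the horizontal outward normals. Along the chords under consideration that meet $\{x>0\}$, the second derivative of $\beta\mathsf t^2$ is $O(\beta^{1/2})$. By \eqref{horizontal}, $x$ is strictly convex along them.

The horizontal space has dimension at least three. At an interior point we can therefore take for $\Pi_p$ a horizontal plane in $\ker\dd x$, and at a boundary point a horizontal plane tangent to $\partial M$. Theorem \ref{thmglobal} applies, with $\mathcal N$ the cone over $\mathcal N_0$. It gives an admissible map on $M\setminus Z$. In the Lorentzian case we let $\beta\to0$ here and use uniqueness.

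By \eqref{horizontal}, a chord through $p\in Z$ with velocity in $\mathcal H$ meets $Z$ only once. Lemma \ref{extend} extends $\Psi$ across $Z$, and the extension is a local isometry by continuity.
\end{proof}

If $\Psi$ is proper, it is a covering of the connected manifold $M_2$. A boundary point has exactly one preimage, so $\Psi$ is then a diffeomorphism.

\begin{proof}[Proof of Theorem \ref{thmlorentz}]
It remains to prove that $\Psi$ is proper. Let $\mathsf t_2$ be a proper function on $M_2$ with timelike gradient. After a change of sign, $\mathsf t_2\circ\Psi$ increases along the timelike curves oriented like $\partial_{\mathsf t}$. On $\partial M$ it is proper, so there it tends to $\pm\infty$ uniformly as $\mathsf t\to\pm\infty$.

The field $\partial_{\mathsf t}$ is uniformly timelike. Hence there is $L_0$ such that every point at time $\mathsf t$ is joined by timelike curves to boundary points at times $\mathsf t-L_0$ and $\mathsf t+L_0$. It follows that $\mathsf t_2\circ\Psi$ is proper on $M$, and so is $\Psi$.
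\end{proof}

\begin{proof}[Proof of Theorem \ref{thmriemann}]
Since $M$ is compact, $\Psi$ is proper, and lens rigidity follows. Suppose now that $B$ is simple and that the boundary distance functions agree. Then so do the induced boundary metrics. We verify the hypothesis of Lemma \ref{whole}.

Extend $\pi$ to a Riemannian submersion $M'\to B'$ over a slightly larger simple manifold, and extend $g$ to $M'$, keeping it close to $g_0$. The projection does not increase $g_0$-lengths, and it preserves only those of horizontal curves. So a horizontal geodesic is the unique shortest path in $M'$ between any two of its points. One that lies in $M$ can be prolonged with this property, and so has no conjugate points.

These two properties persist for the $g$-chords tangent to $\mathcal N_0$, if $\mathcal N_0$ and $\|g-g_0\|_{C^2}$ are small. Indeed, the exponential maps converge in $C^1$, which excludes conjugate points. Competing shortest paths in $M'$ would subconverge to a horizontal minimizer, possibly constant, in the interior of $M'$. They would then be geodesics, contradicting local injectivity of the exponential maps. Thus the boundary distance function $\mathrm{dist}$ is smooth near the end points $(y,y')$ of such a chord.

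The rest is the classical argument of \cite{Michel}. A shortest path in $M_2$ from $y$ to $y'$ meets no third boundary point $y''$. Otherwise
\[
\mathrm{dist}(y,y'')+\mathrm{dist}(y'',y')=\mathrm{dist}(y,y'),
\]
and $M$ would contain a second shortest path. So this path is a geodesic of the same length as the chord. By the first variation formula, the tangential parts of its initial and final unit velocities are $-\nabla_y\mathrm{dist}$ and $\nabla_{y'}\mathrm{dist}$, as they are in $M$. The lens data therefore agree on the chord.
\end{proof}

\end{document}
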